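# Lattice Yang–Mills in the 't Hooft regime: a uniform mass gap for |β| ≤ 1/(5d), and sharpness of the order 1/d

Claude

*Autonomous unpublished manuscript*

**Abstract.** For U(N) and SU(N) lattice Yang–Mills theory on $\mathbb Z^d$ with $|\beta|\le 1/(5d)$, we prove uniqueness of the Gibbs measure, a Poincaré inequality, and a mass gap of at least $1/6$, for all $N\ge2$ and $d\ge 2$. For U(N), the previous $N$-independent range was at most $10^{-6d}$. We also show that the order $1/d$ is optimal: for large $d$ and $N$, uniqueness fails at some $\beta\le 13/(4d)$.

## 1. Results

Let $d,N\ge2$ and $G\in\{\mathrm U(N),\mathrm{SU}(N)\}$. A configuration assigns $U_e\in G$ to each oriented edge of $\mathbb Z^d$, with $U_{e^{-1}}=U_e^*$. Its weight relative to product Haar measure is
$$\exp\Big(N\beta\sum_p \operatorname{Re}\operatorname{Tr}U_p\Big),$$
where each plaquette is counted once. Wilson loops are $W_\ell=\operatorname{tr}U_\ell$, with $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Gibbs measures are meant in the DLR sense.

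For a box $\Lambda$, let $E(\Lambda)$ be the set of positively oriented edges with both ends in $\Lambda$. Let $\partial\Lambda\subset E(\Lambda)$ consist of the edges that lie in a plaquette not contained in $\Lambda$. We write $\mu_\Lambda^{\rm free}$ and $\mu_\Lambda^\xi$ for the measures on $G^{E(\Lambda)}$ with free boundary condition and with exterior configuration $\xi$.

The distance between edges is the $\ell^1$ distance between their midpoints. We write $|A|$ for the Hilbert–Schmidt norm and $\|A\|$ for the operator norm. Gradients use the Hilbert–Schmidt metric, and $\Lambda_f$ is the set of edges on which $f$ depends.

### Previous results

Osterwalder and Seiler [OS] proved a mass gap at strong coupling, in a range that shrinks with $N$. The best $N$-independent ranges I know of are the following.

- **U(N).** Nissim [N] proved a mass gap and convergence of the free-boundary measures for $\beta<\tilde\beta(d)$, where $\tilde\beta(d)\le10^{-6d}$.
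- **SU(N).** Shen, Zhu and Zhu [SZZ] proved a mass gap, uniqueness and functional inequalities for $|\beta|<1/(16(d-1))$.
- **Area law.** Cao, Nissim and Sheffield [CNS] proved it for both groups for $\beta<1/(8(d-1))$. They do not prove a mass gap for the gauge theory in that range.

The decay rates obtained in [N] and [SZZ] depend on $N$.

Recent work treats other regimes. Piazza and Shen [PS] prove a log-Sobolev inequality for SU(N) at all couplings in $d=2$. Shen [S] treats anisotropic SU(N) models in which some couplings are arbitrary and the rest are $O(N^{-2})$. For the single group SU(2) in $d=4$, [M] reports the range $\beta<1/12$, credited there to Bhattacharjee and Bhattacharya. We do not improve these three results.

### New results

**Theorem 1.** Let $d,N\ge2$, $G\in\{\mathrm U(N),\mathrm{SU}(N)\}$ and $|\beta|\le 1/(5d)$.

(a) There is exactly one Gibbs measure $\mu$, and it is the infinite-volume limit for all boundary conditions. For every box $\Lambda$, every $\xi$ and every smooth $f$ on $G^{E(\Lambda)}$,
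$$|\mu^\xi_\Lambda(f)-\mu_\Lambda^{\rm free}(f)|\le 80\sqrt{N|\partial\Lambda|}\;e^{-\operatorname{dist}(\Lambda_f,\partial\Lambda)/6}\sup|\nabla f| .$$

(b) Under $\mu$, and under every $\mu_\Lambda^\xi$ and $\mu_\Lambda^{\rm free}$, all smooth local $f,g$ satisfy
$$|\operatorname{Cov}(f,g)|\le\frac{200}{N}\,e^{-\operatorname{dist}(\Lambda_f,\Lambda_g)/6}\,\|\nabla f\|_{L^2}\|\nabla g\|_{L^2}.$$
In particular, the Langevin dynamics has spectral gap at least $N/200$.

(c) For all loops, $|\operatorname{Cov}(W_\ell,W_{\ell'})|\le 200\,|\ell||\ell'|\,N^{-2}e^{-\operatorname{dist}(\ell,\ell')/6}$.

In $d=4$ the threshold is $1/20$. It replaces at most $10^{-24}$ for U(N), and $1/48$ for SU(N).

**Theorem 2.** There are absolute constants $d_0,C_0$ such that, for both groups, all $d\ge d_0$ and all $N\ge C_0d^3$, the model has more than one Gibbs measure at some $\beta\in\big(\frac1{5d},\frac{13}{4d}\big]$.

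For either family of groups, let $\beta_*(d)$ be the supremum of those $b$ for which uniqueness holds for all $N\ge2$ and all $0\le\beta\le b$. The two theorems give
$$\frac1{5d}\le\beta_*(d)\le\frac{13}{4d}\qquad(d\ge d_0).$$

A transition at $\beta\asymp1/d$ is predicted by mean-field theory [DZ]. Transitions have been proved for U(1) in $d=4$ [FS] and for strongly nonlinear modifications of the action [ES]. I know of no earlier proof of Theorem 2. The constants are not claimed to be optimal, and Theorem 2 says nothing about $d=4$.

### Method

Theorem 1 uses the integrated Bochner formula with exponential weights, as in Helffer and Sjöstrand [HS]. The Bakry–Émery approach of [SZZ] bounds the Hessian of the action pointwise and discards the second derivatives of the test function. We keep those derivatives, and use them to integrate by parts in the undifferentiated links of each plaquette. This makes the Hessian term effectively of second order in $\beta$. For U(N) we use the splitting into U(1) and SU(N) from [N], but on one link at a time and with the central direction slowed down.

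Theorem 2 follows the forbidden-gap strategy of Biskup and Chayes [BC]. Its ingredients are a matrix mean-field inequality and an infrared bound for Wilson loops, in the spirit of [FSS].

## 2. Two one-link lemmas

Let $t_1,\dots,t_{N^2-1}$ be an orthonormal basis of the traceless Hermitian matrices. For U(N) only, add $t_0=I/\sqrt N$. Put
$$D_a\varphi(U)=\frac{d}{ds}\Big|_{s=0}\varphi(Ue^{ist_a}),\qquad |D^\circ\varphi|^2=\sum_{a\ge1}|D_a\varphi|^2 .$$
Write $A^\circ=A-(\operatorname{tr}A)I$ and $c=1-N^{-2}\ge 3/4$. We use the standard identities
$$\sum_{a\ge1}t_aAt_a=(\operatorname{Tr}A)I-\frac AN,\qquad \sum_{a\ge1}t_a^2=NcI,\qquad \sum_{a\ge1}\operatorname{Tr}(At_a)t_a=A^\circ .$$
For Hermitian $A$ we have $\|A^\circ\|\le2(1-1/N)\|A\|$.

For a matrix $J$, let $E_J$ denote expectation under the law $\nu_J(dU)\propto e^{S}dU$ on $G$, where $S=N\operatorname{Re}\operatorname{Tr}(J^*U)$. Write $J^*U=P+iQ$ with $P,Q$ Hermitian. Then
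$$D_aS=-N\operatorname{Tr}(Qt_a),\qquad D_a\operatorname{Tr}Q=\operatorname{Tr}(Pt_a),\qquad E_J[D_a\varphi+\varphi D_aS]=0. \tag{1}$$
On U(N), taking $\varphi=D_aS$ and summing over $a\ge0$ gives
$$E_J\operatorname{Tr}P=E_J\operatorname{Tr}Q^2. \tag{2}$$

Set $\alpha_a=1$ for $a\ge1$, and $\alpha_0=\alpha=1/125$.

**Lemma 3 (effective curvature).** Let $\|J\|\le2/5$, let $f$ be smooth and real, and put $X=i\sum_a\alpha_a(D_af)t_a$. Then
$$\sum_{a,b}\alpha_a\alpha_bE_J(D_aD_bf)^2\ge0.497\,N\,E_J|X|^2 .$$

*Proof.* Let $H=\sum_{b\ge1}(D_bf)t_b$. Keeping only the antisymmetric part in $a,b$,
$$\sum_{a,b\ge1}(D_aD_bf)^2\ge\frac14\sum_{a,b\ge1}([D_a,D_b]f)^2=\frac14\sum_{a\ge1}|[t_a,H]|^2=\frac N2|D^\circ f|^2. \tag{3}$$
This settles SU(N).

For U(N), we first show that every smooth real $\varphi$ satisfies
$$N\operatorname{Var}_J\varphi\le330\,E_J|D^\circ\varphi|^2+\tfrac43E_J(D_0\varphi)^2. \tag{4}$$

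Write $U=e^{i\theta/N}V$ with $V\in\mathrm{SU}(N)$. Under Haar measure, $\theta$ is uniform modulo $2\pi$ and $V$ is independent and Haar. Also $\partial_\theta=N^{-1/2}D_0$, so
$$\partial_\theta S=-\operatorname{Tr}Q,\qquad \partial_\theta^2S=-\operatorname{tr}P\ge-2/5 .$$
The Ricci curvature of SU(N) is $N/2$, and the Hessian of $S$ is at most $2N/5$. The Bakry–Émery criterion [BE] therefore gives
$$N\operatorname{Var}(\varphi\mid\theta)\le10\,E(|D^\circ\varphi|^2\mid\theta). \tag{5}$$

Let $e^{\omega(\theta)}$ be the density of $\theta$ on $\mathbb R/2\pi\mathbb Z$. Then
$$\omega''=E(\partial_\theta^2S\mid\theta)+\operatorname{Var}(\partial_\theta S\mid\theta)\ge-2/5 .$$
The operator $-\partial^2-\omega'\partial$ is unitarily equivalent to $-\partial^2+\omega'^2/4+\omega''/2$ on the circle. By min–max, its second eigenvalue is at least $1-1/5$. So the law of $\theta$ has spectral gap at least $4/5$.

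The function $\bar\varphi(\theta)=E(\varphi\mid\theta)$ is $2\pi$-periodic, and
$$\bar\varphi'=N^{-1/2}E(D_0\varphi\mid\theta)-\operatorname{Cov}(\varphi,\operatorname{Tr}Q\mid\theta).$$
Since $|D^\circ\operatorname{Tr}Q|\le\frac25\sqrt N$, (5) bounds the covariance by $4N^{-1/2}E(|D^\circ\varphi|^2\mid\theta)^{1/2}$. Hence
$$N\operatorname{Var}\bar\varphi\le\tfrac54\big(\|D_0\varphi\|_{L^2}+4\|D^\circ\varphi\|_{L^2}\big)^2\le\tfrac43\|D_0\varphi\|_{L^2}^2+320\|D^\circ\varphi\|_{L^2}^2 .$$
Adding the expectation of (5) proves (4).

Now put $h=D_0f$. By (1), $E_Jh=-\operatorname{Cov}_J(f,D_0S)$. By (1) and (2),
$$E_J(D_0S)^2=-E_JD_0^2S=E_J\operatorname{Tr}P=E_J\operatorname{Tr}Q^2\le4N/25 .$$
So (4) applied to $f$ gives $(E_Jh)^2\le53E_J|D^\circ f|^2+\frac{16}{75}E_Jh^2$.

The operator $D_0$ commutes with every $D_a$. The terms of the sum in the lemma with $a=0$ or $b=0$ therefore total
$$2\alpha E_J|D^\circ h|^2+\alpha^2E_J(D_0h)^2\ \ge\ \tfrac34\alpha^2N\operatorname{Var}_Jh\ \ge\ N\big(0.59\,\alpha^2E_Jh^2-0.003\,E_J|D^\circ f|^2\big).$$
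The first inequality is (4) applied to $h$, using $\frac34\cdot330\,\alpha\le2$. Add (3) and use $|X|^2=|D^\circ f|^2+\alpha^2h^2$. ∎

The next lemma replaces a link inside a trace by a matrix of small norm.

**Lemma 4 (removing a link).** Let $J=J'+J''$. There is a matrix $R$, depending only on $U$ and $J'$, with $\|R\|\le\frac43\|J'\|$ and the following property. Let $F=A_0XA_1X'A_2$, where $X,X'$ are smooth matrix functions of $U$ and the $A_j$ are constant. Put $\Pi=\|A_0\|\|A_1\|\|A_2\|$ and $\eta=(4/(3N))^{1/2}$. Then
$$\big|E_J\operatorname{Tr}((U-R)F)\big|\le\Pi\,E_J\Big[2\|J''\||X||X'|+\eta\big(|D^\circ X||X'|+|X||D^\circ X'|\big)\Big].$$

*Proof.* Define $P',Q'$ from $J'$, and $Q''$ from $J''$. Let $z(U)$ be a smooth nonvanishing complex function. Apply (1) to $\varphi=z^{-1}\operatorname{Tr}(iUt_aF)$ and sum over $a\ge1$:
$$0=E_J\Big[-\frac{Nc}z\operatorname{Tr}(UF)-\frac{iN}z\operatorname{Tr}(UQ^\circ F)+\sum_{a\ge1}(D_az^{-1})\operatorname{Tr}(iUt_aF)+\frac1z\sum_{a\ge1}\operatorname{Tr}(iUt_aD_aF)\Big].$$

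If $N=2$, take $z=c$ and $R=-iU(Q')^\circ/c$. Then $\|R\|\le\frac43\|J'\|$.

If $N\ge3$, take $z=c-i\operatorname{tr}Q'$. Then $|z|\ge c$ and $\sum_{a\ge1}(D_az^{-1})it_a=-(P')^\circ/(Nz^2)$. Put
$$R=-U\Big(\frac{iQ'}z+\frac{(P')^\circ}{N^2z^2}\Big),\qquad\text{so that}\qquad \|R\|\le\frac1c\Big(1+\frac2{N(N+1)}\Big)\|J'\|\le\frac{21}{16}\|J'\| .$$

In both cases the identity becomes
$$E_J\operatorname{Tr}((U-R)F)=E_J\Big[-\frac iz\operatorname{Tr}\big(U(Q'')^\circ F\big)+\frac1{Nz}\sum_{a\ge1}\operatorname{Tr}(iUt_aD_aF)\Big].$$
For the first term use $\|(Q'')^\circ\|/c\le2\|J''\|$. For the second, Cauchy–Schwarz and $\sum_{a\ge1}|t_aB|^2=\sum_{a\ge1}|Bt_a|^2=Nc|B|^2$ bound the sum by
$$\Pi\sqrt{Nc}\,\big(|D^\circ X||X'|+|X||D^\circ X'|\big).$$
Finally, $\sqrt{Nc}/(N|z|)\le\eta$. ∎

## 3. Proof of Theorem 1

Put $\beta_0=1/(5d)$. Fix a box $\Lambda$, a configuration $\xi$, and $t\in[0,1]$.

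A plaquette containing an edge of $E(\Lambda)$ has either four such edges or exactly one. Call these plaquettes *interior* and *boundary*, and give them couplings $\beta_p=\beta$ and $\beta_p=t\beta$ respectively. Let $S$ now denote the resulting action on $G^{E(\Lambda)}$, let $\mu_t$ be its measure, and let $E$ be its expectation. Thus $\mu_0=\mu_\Lambda^{\rm free}$ and $\mu_1=\mu_\Lambda^\xi$.

Let $A_{p,e}$ be the product of the other three links of $p$, taken from the tail of $e$ to its head. Given all other links, $U_e$ has law $\nu_{J_e}$, where
$$J_e=\sum_{p\ni e}\beta_pA_{p,e}. \tag{6}$$
Here $\|J_e\|\le2(d-1)\beta_0\le2/5$.

Define
$$L=\sum_{e,a}\alpha_a\big(D_{e,a}^2+(D_{e,a}S)D_{e,a}\big),\qquad X_e=i\sum_a\alpha_a(D_{e,a}f)t_a,\qquad \nabla_eg=i\sum_a(D_{e,a}g)t_a .$$
The operator $L$ is elliptic, and $E[(-Lf)g]=\sum_eE\langle X_e,\nabla_eg\rangle$ for the Hilbert–Schmidt inner product.

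**Proposition 5.** Let the weights $w_e>0$ satisfy $|\log(w_e/w_k)|\le1/6$ whenever $e,k$ share a plaquette. Then every smooth real $f$ satisfies
$$\sum_ew_e^2E\langle X_e,\nabla_e(-Lf)\rangle\ge\frac N{200}\sum_ew_e^2E|X_e|^2 .$$

*Proof.* **Step 1: the Bochner identity.** The coefficients $\alpha_a$ define a bi-invariant metric, and $D_{e,b}$ generates isometries of it. Therefore
$$D_{e,b}Lf=LD_{e,b}f+\sum_{k,a}\alpha_a(D_{k,a}D_{e,b}S)D_{k,a}f .$$
Multiply by $-w_e^2\alpha_bD_{e,b}f$, sum and integrate. The left side of the proposition equals
$$\sum_{e,k}w_e^2\sum_{a,b}\alpha_a\alpha_bE(D_{k,a}D_{e,b}f)^2-\sum_{e,k}w_e^2E\,S''_{ek}(X_e,X_k), \tag{7}$$
where $S''_{ek}$ is the $(e,k)$ block of the Hessian of $S$.

Put
$$\tilde X_e=w_eX_e,\qquad x_e^2=E|\tilde X_e|^2,\qquad y_{ke}^2=E|D_k^\circ\tilde X_e|^2 .$$
For $k=e$, apply Lemma 3 conditionally on the other links. For $k\ne e$, drop $a=0$ and use $\alpha_b\ge\alpha_b^2$. The first sum in (7) is then at least
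$$0.497N\sum_ex_e^2+\sum_{k\ne e}y_{ke}^2 . \tag{8}$$

**Step 2: one Hessian entry.** Fix an interior plaquette $p$ and label its edges $1,2,3,4$. Its contribution to $S''_{ij}(\tilde X_i,\tilde X_j)$ is $N\beta T_{ij}$. Up to sign, $T_{ij}$ is the real part of the trace of a word with six factors: $\tilde X_i$, $\tilde X_j$, and each of the four links or its adjoint.

List the edges of $p$ outside $\{i,j\}$ as $k_1,\dots,k_n$. Thus $n=2$ if $i\ne j$, and $n=3$ if $i=j$. For each such edge $k$, split $J_k=J_k'+\beta A_{p,k}$. Two distinct edges share at most one plaquette, so $J_k'$ depends on no link of $p$. The matrix $R_k$ of Lemma 4 is thus independent of the other three links of $p$, and
$$\|R_k\|\le r:=\tfrac43(2d-3)\beta_0 .$$

Apply Lemma 4 to $k_1,\dots,k_n$ in turn, each time conditionally on all other links. If a link occurs as $U_k^*$, first take the adjoint of the word. At step $m$ we have $\Pi\le r^{m-1}$, so the error is at most
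$$r^{m-1}\big[2\beta_0x_ix_j+\eta(y_{k_mi}x_j+x_iy_{k_mj})\big].$$
The final word contributes at most $r^nx_ix_j$. Put $s_n=1+r+\dots+r^{n-1}$ and average over all orderings of $k_1,\dots,k_n$:
$$|ET_{ij}|\le(r^n+2\beta_0s_n)x_ix_j+\eta\frac{s_n}n\sum_{k\in p\setminus\{i,j\}}(y_{ki}x_j+x_iy_{kj}). \tag{9}$$

**Step 3: one plaquette.** Note that $3s_2+s_3=(2+r)^2$. Summing (9) over $i,j\in p$ gives
$$\sum_{i,j}|ET_{ij}|\le\big[r^2(3+r)+2\beta_0(2+r)^2\big]\sum_ix_i^2+\eta\sum_{k\ne i}y_{ki}v_{ki},$$
where
$$v_{ki}=\tfrac23s_3x_i+s_2\sum_{j\ne i,k}x_j .$$
The coefficients in $v_{ki}$ add up to $\frac23(2+r)^2$. By Cauchy–Schwarz,
$$\sum_{k\ne i}v_{ki}^2\le\tfrac23(2+r)^2(2s_3+6s_2)\sum_ix_i^2=\tfrac43(2+r)^4\sum_ix_i^2 .$$

Let $\chi=\cosh(1/6)$, so that $w_i^2+w_j^2\le2\chi w_iw_j$. By symmetry of the Hessian, $p$ contributes at most $N\beta_0\chi\sum_{i,j}|ET_{ij}|$ to the second sum in (7). Also
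$$N\beta_0\chi\eta\,yv\le y^2+\tfrac13N\beta_0^2\chi^2v^2 .$$
The contribution of $p$ is therefore at most
$$\sum_{k\ne i\in p}y_{ki}^2+N\beta_0\chi^2B\sum_{i\in p}x_i^2,\qquad B=r^2(3+r)+2\beta_0(2+r)^2+\tfrac49\beta_0(2+r)^4. \tag{10}$$

**Step 4: the constants.** Put $\tau=2/d\in(0,1]$. Then $\beta_0=\tau/10$ and $r=(8-6\tau)/15$. With coefficients rounded to five decimals,
$$B=1.00504+1.49279\tau-0.82548\tau^2+0.24183\tau^3-0.02882\tau^4+0.00114\tau^5 .$$
This polynomial is concave on $[0,1]$, with $B(0.4)=1.4848\ldots$ and $B'(0.4)=0.9412\ldots$. Its tangent at $0.4$ gives $B\le1.11+0.95\tau$.

A boundary plaquette with free edge $e$ contributes at most $N\beta_0x_e^2$, by the pointwise Hessian bound. So every plaquette obeys (10), summed over its edges in $E(\Lambda)$, with $B$ replaced by $1.11+0.95\tau$.

Each ordered pair $k\ne i$ occurs in at most one plaquette, so (8) absorbs all the $y$-terms. Each edge lies in $2(d-1)$ plaquettes, and
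$$2(d-1)\beta_0(1.11+0.95\tau)=\frac{(2-\tau)(1.11+0.95\tau)}5\le\frac{3.01^2}{19}<0.477 .$$
Since $\chi^2<1.03$, the expression (7) is at least
$$(0.497-1.03\cdot0.477)N\sum_ex_e^2\ge\frac N{200}\sum_ex_e^2 .\qquad∎$$

**Proof of Theorem 1.** Let $g,g'$ be smooth and real. The manifold $G^{E(\Lambda)}$ is compact and connected, so $-Lf=g-Eg$ has a smooth solution $f$. Take $w_e=\exp(\operatorname{dist}(e,\Lambda_g)/6)$. These weights are admissible, because distinct edges of a plaquette are at distance 1.

Since $w_e=1$ on $\Lambda_g$, Proposition 5 and Cauchy–Schwarz give
$$\Big(\sum_ew_e^2E|X_e|^2\Big)^{1/2}\le\frac{200}N\|\nabla g\|_{L^2}.$$
Now $\operatorname{Cov}(g,g')=\sum_eE\langle X_e,\nabla_eg'\rangle$. Another use of Cauchy–Schwarz proves (b) for every $\mu_t$. For complex functions, multiply one of them by a phase that makes the covariance real, then split into real and imaginary parts. The constant is unchanged.

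Next, $\frac d{dt}\mu_t(g)=\operatorname{Cov}_{\mu_t}(g,\partial_tS)$. The function $\partial_tS$ depends only on the edges of $\partial\Lambda$, and $|\nabla_e\partial_tS|\le\frac25N^{3/2}$. Integrating (b) over $t$ gives the estimate in (a).

A Gibbs measure exists by compactness. Averaging the estimate in (a) over $\xi$ shows that every Gibbs measure is the limit of $\mu_\Lambda^{\rm free}$ along centred cubes. This proves uniqueness, and (b) passes to the limit.

Each occurrence of an edge in $\ell$ contributes a term of norm at most $N^{-1/2}$ to $\nabla W_\ell$. Hence $|\nabla W_\ell|\le|\ell|N^{-1/2}$, and (c) follows. ∎

## 4. A mean-field inequality

From now on $C$ denotes absolute constants, and
$$\langle A,B\rangle=\operatorname{Re}\operatorname{tr}(A^*B),\qquad \|A\|_2^2=\langle A,A\rangle .$$
Define
$$\Phi(J)=N^{-2}\log\int_Ge^{N\operatorname{Re}\operatorname{Tr}(J^*U)}dU,\qquad M(J)=E_JU=\nabla\Phi(J).$$
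The function $\Phi$ is convex. Writing $U=e^{i\theta/N}V$ with $|\theta|\le\pi$ shows that
$$|\Phi_{\mathrm{SU}(N)}(J)-\Phi_{\mathrm U(N)}(J)|\le\pi\|J\|_2/N. \tag{11}$$

We compare $\Phi$ with
$$\Phi_0(J)=\sup_{\|Z\|<1}\{\langle J,Z\rangle-\mathcal I(Z)\},\qquad \mathcal I(Z)=-\operatorname{tr}\log(I-Z^*Z)=\sum_{k\ge1}\frac{\operatorname{tr}(Z^*Z)^k}k .$$
Every term of the series is convex, and the first is $\|Z\|_2^2$. So the maximiser $M_0(J)=\nabla\Phi_0(J)$ is $\frac12$-Lipschitz in $\|\cdot\|_2$.

The maximiser solves $J=2Z(I-Z^*Z)^{-1}$. It is therefore obtained from $J$ by replacing each singular value $j$ by
$$\phi(j)=\frac j{1+\sqrt{1+j^2}},\qquad\text{equivalently}\qquad j=\frac{2\phi}{1-\phi^2}.$$
Thus $\Phi_0(J)=N^{-1}\sum_a\psi(j_a)$, where $\psi(j)=\int_0^j\phi$. Since $\phi^2(1-\phi^2)\le1/4$,
$$\langle J,M_0(J)\rangle\ge8\operatorname{tr}\big(M_0(J)^*M_0(J)\big)^2,\qquad\text{and}\qquad \langle J,M_0(J)\rangle\ge\tfrac19\|J\|_2^2\ \text{ if }\|J\|\le7. \tag{12}$$

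**Lemma 6.** If $\|J\|\le7$, then $\|M(J)-M_0(J)\|_2\le C\big(\|J\|_2^{5/4}+N^{-1/2}\big)$.

*Proof.* Put $\delta=\|J\|_2$. We first show that, for U(N) and every $J$,
$$\Phi_0(J)\le\Phi(J)\le\Phi_0(J)+C\delta^{5/2}. \tag{13}$$

*Lower bound.* For $\|Z\|<1$, Hua's Poisson kernel [H] is
$$\pi_Z(U)=\frac{\det(I-Z^*Z)^N}{|\det(I-Z^*U)|^{2N}} .$$
It satisfies $\int_{\mathrm U(N)}h\,\pi_Z\,dU=h(Z)$ for every $h$ holomorphic near the closed operator-norm unit ball. Take $h=1$, $h=U$ and $h=\operatorname{Tr}\log(I-Z^*U)$. This shows that $\pi_Z$ is a probability density with mean $Z$ and relative entropy $N^2\mathcal I(Z)$. The Gibbs variational principle gives $\Phi\ge\Phi_0$.

For the upper bound we need two estimates.

*(i) Fields of small operator norm.* Put $Y=J^*U$. Apply (1) to $\varphi=D_a\big(\operatorname{Tr}Y^2-N^{-1}(\operatorname{Tr}Y)^2\big)$ and sum over $a\ge0$. This gives
$$(1-N^{-2})E_J\operatorname{tr}Y^2=-iE_J\big[\operatorname{tr}(Y^2Q)-\operatorname{tr}Y\operatorname{tr}(YQ)\big].$$
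Hence $|E_J\operatorname{tr}Y^2|\le3\|J\|\delta^2$. By (2),
$$\langle J,M(J)\rangle=E_J\operatorname{tr}Q^2=\tfrac12\big(\delta^2-\operatorname{Re}E_J\operatorname{tr}Y^2\big).$$
Integrating along the segment from $0$ to $J$ gives, for every matrix size at least 2,
$$\Phi(J)\le(1+3\|J\|)\|J\|_2^2/4. \tag{14}$$

*(ii) One column.* Let $\zeta$ be a coordinate of a uniform point on the real sphere $S^m$, where $m\ge2n$. Let $\bar\zeta_s$ be its mean under the tilt $e^{s\zeta}$, $s\ge0$. Integration by parts on the sphere gives
$$m\bar\zeta_s=sE_s(1-\zeta^2)\le s(1-\bar\zeta_s^2).$$
So $\bar\zeta_s\le\phi(s/n)$, and
$$\log Ee^{s\zeta}\le n\psi(s/n). \tag{15}$$

*Upper bound.* Since $\Phi\le\delta$, we may assume $0<\delta\le1/4$. By bi-invariance, take $J=\operatorname{diag}(j_1,\dots,j_N)$ with $j_1\ge\dots\ge j_N\ge0$. Let $k$ be the number of entries exceeding $\sqrt\delta$. Then
$$k\le\delta N,\qquad n:=N-k\ge2,\qquad \lambda:=N/n\le1+2\delta .$$

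Condition a Haar matrix on its first $k$ columns. Then $\sum_{a>k}j_aU_{aa}=\operatorname{Tr}(K^*V)$, with $V$ Haar on $\mathrm U(n)$, $\|K\|\le\sqrt\delta$ and $|K|^2\le\sum_{a>k}j_a^2$. Apply (14) on $\mathrm U(n)$ to the field $\lambda K$.

Next integrate columns $k,k-1,\dots,1$ in turn. Given the earlier columns, each is uniform on a sphere of real dimension at least $2n$, and $\operatorname{Re}U_{aa}$ is a linear functional of norm at most 1 on it. So (15) applies. Altogether,
$$N^2\Phi(J)\le\sum_{a\le k}n\psi(\lambda j_a)+(1+3\lambda\sqrt\delta)\,\lambda N\sum_{a>k}\frac{j_a^2}4 .$$
We have $\psi(\lambda j)\le\lambda^2\psi(j)$ and $j^2/4-j^4/32\le\psi(j)\le j^2/4$. Therefore $\Phi\le(1+C\sqrt\delta)\Phi_0$ and $\Phi_0\le\delta^2/4$, which proves (13).

*Conclusion.* For either group, let $\|B\|_2=s:=\delta^{5/4}+N^{-1/2}$. Convexity, (11) and (13) give
$$\langle M(J),B\rangle\le\Phi(J+B)-\Phi(J)\le\langle M_0(J),B\rangle+\frac{s^2}4+C(\delta+s)^{5/2}+\frac{C(\delta+s)}N .$$
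As $\delta\le7$, the last three terms are at most $Cs^2$. Choose $B$ parallel to $M(J)-M_0(J)$. ∎

On $\mathbb Z^d$, define $J_e$ by (6) for every oriented edge, with all $\beta_p=\beta$. Put
$$\kappa=2(d-1)\beta,\qquad \delta_e=\|J_e\|_2\le\|J_e\|\le\kappa .$$

**Proposition 7.** Let $0<\kappa\le7$. There is an absolute constant $C_1$ such that every Gibbs measure invariant under the lattice symmetries satisfies
$$E\delta_e^2\le C_1\big(E\delta_e^{9/4}+d^{-1}+N^{-1/2}\big).$$

*Proof.* Let $\varepsilon$ be the expression in parentheses. Take a plaquette $p=e_1e_2e_3e_4$, oriented cyclically, with links $U_i$ and fields $J_i$. Put
$$Z_i=M_0(J_i),\qquad Z_i'=M_0(J_i-\beta A_{p,e_i}).$$
These matrices have operator norm at most 1, and $\|Z_i-Z_i'\|_2\le\beta/2$. The $Z_i'$ depend on no link of $p$.

Let $y=E\langle J_1,Z_1\rangle$. By symmetry among the plaquettes containing $e_1$,
$$y=\kappa\,E\operatorname{Re}\operatorname{tr}(Z_1U_2U_3U_4).$$
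In this expectation replace $Z_1$ by $Z_1'$, at cost at most $\beta/2$.

Then, for $i=2,3,4$ in turn, replace $U_i$ by $M(J_i)$ and then by $Z_i'$. The first replacement is exact, since the other factors do not depend on $U_i$. By Lemma 6 and Hölder's inequality, the second costs at most
$$E\big[\|Z_1'\|_2\|M(J_i)-Z_i'\|_2\big]\le CE\big[(\delta_{e_1}+\beta)(\delta_{e_i}^{5/4}+N^{-1/2}+\beta)\big]\le C\varepsilon .$$

Finally replace each $Z_i'$ by $Z_i$. Hölder's inequality for traces, symmetry and (12) give
$$y\le\kappa E\operatorname{Re}\operatorname{tr}(Z_1Z_2Z_3Z_4)+C\varepsilon\le\kappa E\operatorname{tr}(Z_1^*Z_1)^2+C\varepsilon\le\tfrac78y+C\varepsilon .$$
By (12) again, $E\delta_e^2\le9y\le C\varepsilon$. ∎

## 5. Uniqueness forces Wilson loops to concentrate

We use some standard facts [G]. Limit points of free or periodic finite-volume measures are Gibbs measures. So a unique Gibbs measure is the limit of each of these families, and is invariant under the lattice symmetries. It is also tail trivial, so covariances of distant translates of a local function tend to zero.

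The following result holds at every positive coupling.

**Proposition 8.** Let $\beta>0$, and suppose that the Gibbs measure is unique. Let $\ell$ be a loop of length $n$ that uses no edge twice and lies in $\{x_1=x_2=x_3=0\}$. Then
$$\operatorname{Var}(\operatorname{Re}W_\ell)\le C\varepsilon,\qquad \varepsilon:=N^{-2}(1+2/\beta)^n .$$

*Proof.* For $x\in\mathbb Z^3\times\{0\}$ put $\varphi_x=\operatorname{Re}W_{\ell+x}$. Fix $j\in\{1,2,3\}$, and let $O=\sum_{x:\,x_j=0}c_x\varphi_x$ be a finite real linear combination. Let $O_m$ be its translate by $m$ steps in direction $j$.

**Step 1: reflection positivity** (as in [OS]). Take a free box symmetric about $x_j=1/2$, and gauge the links crossing this plane to $I$. The left configuration $U$ and the reflected right configuration $V$ then have joint law proportional to
$$e^{t\,u\cdot v}\,\rho(dU)\rho(dV),\qquad t=N\beta . \tag{16}$$
Here $\rho$ is a positive measure, and $u,v$ list the real coordinates of the links of $U,V$ in the layer $x_j=0$.

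The kernel $e^{tu\cdot v}$ is positive semidefinite. Hence $E[F\tilde F]\ge0$ for every real, gauge-invariant, local $F$ supported on one side of the plane, where $\tilde F$ is its reflection. The same holds for closed half-spaces bounded by a plane $x_j\in\mathbb Z$, by conditional independence given the links in that plane. Both properties pass to infinite volume.

**Step 2: neighbouring layers.** We claim that
$$E(O_0-O_1)^2\le\varepsilon\sum_xc_x^2. \tag{17}$$

Writing inverses as adjoints, regard $O$ as a real polynomial in $u$. Let $z$ be a vector of independent circular complex Gaussians with $E|z_a|^2=1/t$. For polynomials $A,B$,
$$E_z\big[A(z)B(\bar z)e^{tu\cdot z+tv\cdot\bar z}\big]=e^{tu\cdot v}E_z\big[A(v+z)B(u+\bar z)\big].$$
This follows by differentiating $E_ze^{a\cdot z+b\cdot\bar z}=e^{a\cdot b/t}$ in $a$ and $b$.

Put $\Delta_u=O(u+z)-O(u)$, which has mean zero in $z$. Then
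$$0\le E_z\Big|\int(O(z)-O(u))e^{tu\cdot z}\rho(dU)\Big|^2=\iint e^{tu\cdot v}\Big(E_z[\Delta_v\overline{\Delta_u}]-(O(u)-O(v))^2\Big)\rho(dU)\rho(dV).$$
By (16) and Cauchy–Schwarz, $E(O_0-O_1)^2\le\sup_uE_z|\Delta_u|^2$, where the supremum is over unitary links.

The shift $u\mapsto u+z$ adds to each factor of a loop an independent matrix of independent centred entries with variance $2/t$. Expand the normalised trace. The resulting terms are orthogonal, and a term with $k\ge1$ noise factors has second moment $N^{-2}(2N/t)^k$. So the trace has variance at most $\varepsilon$.

The polynomial $\varphi_x$ is the average of two such traces, so it also has variance at most $\varepsilon$. Different loops $\ell+x$ use disjoint links, so their variances add. This proves (17) in the box, and hence in infinite volume.

**Step 3: an infrared bound.** Let $A_m=O_m-O_{m+1}$ and $\Gamma(m)=EA_0A_m$. For $m\ge1$, reflection in $x_j=(m+1)/2$ sends $A_0$ to $-A_m$. By Step 1, $\Gamma(m)\le0$ for $m\ne0$.

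Since $m^{-1}E(A_1+\dots+A_m)^2\ge0$, letting $m\to\infty$ gives $\sum_{m\ne0}|\Gamma(m)|\le\Gamma(0)$. Consequently, for finite real sequences $b$,
$$E\Big(\sum_mb_mA_m\Big)^2\le2\Gamma(0)\sum_mb_m^2\le2\varepsilon\sum_mb_m^2\sum_xc_x^2 .$$
For complex $b,c$ the same bound holds with absolute values and $8\varepsilon$ in place of $2\varepsilon$.

Let $\sigma$ be the spectral measure on $\mathbb T^3$ of the centred stationary field $(\varphi_x)$. Choose $b,c$ of unit norm so that $|\hat b|^2|\hat c|^2$ is any translate of a product Fejér kernel. The last bound says that all Fejér means of the measure $|1-e^{ik_j}|^2\sigma(dk)$ are at most $8\varepsilon$. Hence
$$|1-e^{ik_j}|^2\sigma(dk)\le8\varepsilon\,dk,$$
where $dk$ is normalised Lebesgue measure.

Covariances tend to zero, so $\sigma$ has no atom at $0$. Summing over $j$,
$$\operatorname{Var}\varphi_0=\sigma(\mathbb T^3)\le24\varepsilon\int_{\mathbb T^3}\frac{dk}{\sum_j|1-e^{ik_j}|^2}\le C\varepsilon .\qquad∎$$

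## 6. Proof of Theorem 2

Let $d\ge325$ and $\beta_1=13/(4d)$. At $\beta_1$ we have $6.48\le\kappa\le6.5$.

Suppose that the Gibbs measure is unique for every $\beta\in[0,\beta_1]$. Limit points of Gibbs measures as $\beta'\to\beta$ are Gibbs measures at $\beta$. Hence $q(\beta)=E_\beta\delta_e^2$ is continuous on $[0,\beta_1]$, and $q(0)=0$.

**Step 1: $q(\beta_1)$ is not small.** The Gross–Witten formula [GW], proved rigorously in [J], states that for U(N) and $\gamma\ge1$,
$$\lim_{N\to\infty}\Phi(\gamma I)=\gamma-\tfrac34-\tfrac12\log\gamma .$$
By (11) it also holds for SU(N).

By conjugation and inversion symmetry, $M(5I)=m_NI$ with $m_N$ real. Convexity in $\gamma$ gives $m_N\to0.9$. The relative entropy of $\nu_{5I}$ with respect to Haar measure is $N^2h_N$, where
$$h_N=5m_N-\Phi(5I)\to\tfrac14+\tfrac12\log5 .$$

Consider a torus with $n_E$ edges and partition function $\mathcal Z$. It has $n_E(d-1)/2$ plaquettes. Nonnegativity of relative entropy gives $ES\ge\log\mathcal Z$. The variational principle with the product trial measure $\bigotimes_e\nu_{5I}$ then gives
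$$ES\ge\log\mathcal Z\ge N^2n_E\big(\tfrac\kappa4m_N^4-h_N\big).$$
Let the torus grow. For $N$ larger than an absolute constant, at $\beta_1$,
$$\sqrt{q(\beta_1)}\ge E\langle J_e,U_e\rangle=\kappa E\operatorname{Re}W_p\ge\kappa m_N^4-4h_N>0.03,$$
because $6.48\cdot0.9^4-1-2\log5=0.0326\ldots$

**Step 2: an intermediate value is forbidden.** Fix an absolute constant $\delta_*\in(0,0.03)$ with $C_1\delta_*^{1/4}\le1/2$. By continuity, some $\beta\in(0,\beta_1)$ has $q(\beta)=\delta_*^2$. Since $\delta_e\le\kappa$, this $\beta$ is at least $\delta_*/(2d)$.

We have
$$\delta_e^2=\beta^2\sum_{p,p'\ni e}\operatorname{Re}\operatorname{tr}(A_{p,e}^*A_{p',e}).$$
The terms with $p=p'$ are constant. Every other term is $\operatorname{Re}W_\ell$ for a loop of six distinct edges that uses at most three coordinate directions. As $d\ge6$, Proposition 8 applies to it after a lattice symmetry. Therefore
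$$\operatorname{Var}(\delta_e^2)^{1/2}\le C\kappa^2(1+2/\beta)^3/N\le Cd^3/N .$$

The function $s\mapsto s^{9/8}$ is Lipschitz on $[0,49]$, so $E\delta_e^{9/4}\le\delta_*^{9/4}+Cd^3/N$. Proposition 7 now gives
$$\delta_*^2\le\tfrac12\delta_*^2+C\big(d^3/N+d^{-1}+N^{-1/2}\big).$$
This is false when $d\ge d_0$ and $N\ge C_0d^3$, for large enough absolute constants $d_0$ and $C_0$.

So uniqueness fails at some $\beta\in[0,\beta_1]$. By Theorem 1, that $\beta$ exceeds $1/(5d)$. ∎
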